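\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=28mm]{geometry}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{theorr}{Theorem}
\newtheorem{propp}[theorr]{Proposition}

\newcommand\R{\mathbb R}
\newcommand\HH{\mathbb H}
\newcommand\BB{\mathbb B}
\newcommand\cH{\mathcal H}
\newcommand\cT{\mathcal T}
\newcommand\dist{\operatorname{dist}}
\newcommand\ps{\partial_s}
\newcommand\rem{\smallskip\noindent{\bf Remark:} }

\title{\bf Soliton resolution and shape of the blow-up surface for the subconformal semilinear wave equation in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study arbitrary blow-up solutions of the semilinear wave equation with a subconformal power in dimension $N\ge2$. They may be real, complex or vector-valued, and no symmetry is assumed. We first prove soliton resolution at every point of the blow-up surface, characteristic or not: every sequence of times has a subsequence along which the solution in self-similar variables splits, in the energy norm, into a finite and nonempty sum of decoupled Lorentz transforms of stationary solutions. Then we show that these solitons determine the surface. Each of its limits under dilation is the minimum of finitely many light-like planes, one for each soliton whose speed tends to $1$, and of the blow-up cone of at most one self-similar solution. The solitons also give, up to constants, the distance from the surface to the light cone and the blow-up rate in the whole cone. In particular, a point is non-characteristic if and only if this rate is the ODE rate.
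\end{abstract}

\section{Introduction}
\subsection{The problem and known results}
This paper deals with the equation
\begin{equation}\label{waveq}
\left\{\begin{array}{l}
\partial_t^2u=\Delta u+|u|^{p-1}u,\\
(u(0),\partial_tu(0))\in H^1_{loc}\times L^2_{loc}(\R^N),
\end{array}\right.
\qquad N\ge2,\quad 1<p<1+\frac4{N-1},
\end{equation}
where $u(x,t)\in\R^m$ and $m\ge1$. The complex-valued equation is the case $m=2$. Throughout,
\[
a=\frac2{p-1},\qquad \alpha=a-\frac{N-1}2>0 .
\]
We use the standard Cauchy theory (see Ginibre and Velo \cite{GV}, Lindblad and Sogge \cite{LS}). Solutions are locally continuous in time with values in $H^1\times L^2$, are unique in backward light cones, and obey the local conservation laws of energy and momentum. On a given cone, small data on the base give a solution in the whole cone. If $u$ is not global, its maximal domain is
\[
D=\{(x,t)\mid 0\le t<T(x)\},
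\]
where $T$ is positive and $1$-Lipschitz (see Alinhac \cite{Al}). The graph $\Gamma$ of $T$ is the blow-up surface. A point $x_0$ is \emph{non-characteristic} if
\begin{equation}\label{nonchar}
T(x)\ge T(x_0)-\delta_0|x-x_0|\quad\mbox{near }x_0,\mbox{ for some }\delta_0<1,
\end{equation}
and \emph{characteristic} otherwise.

\medskip
For $N=1$ and real solutions, the theory is due to Merle and Zaag \cite{MZ07,MZ08,MZ12a,MZ12b} and C\^ote and Zaag \cite{CZ}. There is one soliton at a non-characteristic point. There are several at a characteristic point, where $\Gamma$ has a corner with light-like sides. Azaiez \cite{Az} found the profile of complex solutions at non-characteristic points. This was extended to vector-valued solutions by Azaiez and Zaag \cite{AZ}, and the characteristic points of complex solutions were described by Azaiez, Jendrej and Zaag \cite{AJZ}. All these proofs start from the explicit list of the stationary solutions in self-similar variables.

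For $N\ge2$ no such list is available. Merle and Zaag determined the blow-up rate at non-characteristic points in \cite{MZ03,MZ05}. At characteristic points they obtained an upper bound away from the boundary of the light cone, and no lower bound. They also treated radial solutions outside the origin \cite{MZ11} and solutions near the explicit solitons \cite{MZ15,MZ16}, and they constructed in \cite{MZ18} a solution in the plane whose blow-up surface is close to a pyramid. Earlier, Caffarelli and Friedman \cite{CF} had proved that $T$ is $C^1$ for $N\le3$, under sign and monotonicity conditions on the data.

The survey of Zaag \cite{Z} presents soliton resolution as the central question of this theory, with an answer for $N=1$ and for the special cases just listed. The shape of $\Gamma$ at a characteristic point in higher dimensions is raised as an open problem in \cite{MZ15}. It is even left open in \cite{MZ16} whether the rescaled solution can tend to zero at such a point. Our aim is to address these questions for all solutions of \eqref{waveq}.

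\medskip
Given a vertex $P=(x_0,t_0)\in\overline D$ with $t_0>0$, the self-similar variables are
\begin{equation}\label{defw}
w_P(y,s)=\tau^au(x,t),\qquad \tau=t_0-t,\quad y=\frac{x-x_0}\tau,\quad s=-\log\tau .
\end{equation}
We write $w_{x_0}$ if $t_0=T(x_0)$. In the unit ball $B$ of $\R^N$, with $\rho(y)=(1-|y|^2)^\alpha$,
\begin{equation}\label{eqw}
\begin{gathered}
\ps^2w=\mathcal Lw-a(a+1)w+|w|^{p-1}w-(2a+1)\ps w-2y\cdot\nabla\ps w,\\
\mathcal Lw=\rho^{-1}\operatorname{div}\big(\rho\nabla w-\rho(y\cdot\nabla w)y\big).
\end{gathered}
\end{equation}
The energy space $\cH=\cH_0\times L^2_\rho$ and the Lyapunov functional of Antonini and Merle \cite{AM} are given by
\begin{gather*}
\|q\|_{\cH}^2=\int_B\big(|\nabla q_1|^2-|y\cdot\nabla q_1|^2+a(a+1)|q_1|^2+|q_2|^2\big)\rho\,dy,\\
E(q)=\frac12\|q\|_\cH^2-\frac1{p+1}\int_B|q_1|^{p+1}\rho\,dy .
\end{gather*}

\subsection{Blow-up rate}
We begin with bounds which hold at all points of $\Gamma$.

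\begin{propp}\label{P1}{\bf (Two-sided bounds in the energy space)}\\
(i) There is $\epsilon_0=\epsilon_0(N,p)>0$ such that for all $x_0\in\R^N$ and $s\ge-\log T(x_0)$,
\[
\epsilon_0\le\|(w_{x_0}(s),\ps w_{x_0}(s))\|^2_\cH\le M,
\]
where $M$ is uniform for $x_0$ in bounded sets.\\
(ii) The surface $\Gamma$ contains no light-like segment: $|T(x)-T(x')|<|x-x'|$ for all $x\ne x'$.
\end{propp}

\rem The rate in the norm without weight depends on the speeds of the solitons. It is given in Theorem \ref{T4}.

\subsection{Blow-up profile}
We call \emph{soliton} any nonzero stationary solution $Q\in\cH_0$ of \eqref{eqw}. For $d\in B$, let
\[
\cT_dQ(y)=\frac{(1-|d|^2)^{a/2}}{(1+d\cdot y)^a}\,Q(\ell_d(y)),\qquad
\ell_d(y)=\frac{d+y_\parallel+\sqrt{1-|d|^2}\,y_\perp}{1+d\cdot y},
\]
where $y_\parallel$ and $y_\perp$ are the components of $y$ parallel and orthogonal to $d$. This is the Lorentz transform of velocity $d$. It maps solitons to solitons, and it moves the origin to $y=-d$. The explicit solitons are $\omega\kappa(d)$, where $\omega\in\R^m$, $|\omega|=1$, $\kappa(d)=\cT_d\kappa_0$ and $\kappa_0^{p-1}=a(a+1)$. The maps $\ell_d$ preserve the hyperbolic distance of $B$, defined by
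\begin{equation}\label{dist}
\cosh\dist(y,z)=\frac{1-y\cdot z}{\sqrt{1-|y|^2}\sqrt{1-|z|^2}} .
\end{equation}
Its balls are denoted by $\BB(z,R)$. Our first main result is the following.

\begin{theorr}\label{T2}{\bf (Soliton resolution at every blow-up point)}
Let $x_0\in\R^N$, and let $s_n\to\infty$ be any sequence. After extraction of a subsequence, there are $k\ge1$, solitons $Q_1,\dots,Q_k$ and velocities $d_{i,n}\in B$, with $d_{i,n}\to d_i\in\overline B$, such that
\begin{equation}\label{res}
\left\|\begin{pmatrix}w_{x_0}(s_n)\\ \ps w_{x_0}(s_n)\end{pmatrix}-\sum_{i=1}^k\begin{pmatrix}\cT_{d_{i,n}}Q_i\\0\end{pmatrix}\right\|_\cH\to0,\qquad
\dist(d_{i,n},d_{j,n})\to\infty\ \mbox{ for }i\ne j .
\end{equation}
Moreover, $\lim_{s\to\infty}E(w_{x_0}(s),\ps w_{x_0}(s))=\sum_iE(Q_i,0)$.
\end{theorr}

\rem There are no exceptional times: the distance from $w_{x_0}(s)$ to the set of decoupled sums of solitons tends to $0$ as $s\to\infty$. This is the form that the resolution takes when the stationary solutions are not classified (compare Jendrej, Lawrie and Schlag \cite{JLS}). We do not prove that $k$, the $Q_i$ or the $d_i$ are independent of the sequence, except in Theorem \ref{T5} (ii). For $N\ge3$, there are infinitely many radial sign-changing solitons, by Section \ref{S2} and Bhakta and Sandeep \cite{BS}.

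\medskip
Theorem \ref{T2} concerns the inside of the light cone, whereas $\Gamma$ lies outside. Two notions will connect them. First, we locate the solitons at time $s$, without extracting a subsequence, by
\begin{equation}\label{Sigma}
\Sigma(s)=\Big\{z\in B\ \Big|\ \int_{\BB(z,1)}|w_{x_0}(y,s)|^{p+1}\rho\,dy\ge\mu_0\Big\},\qquad
\gamma(s)=\max_{z\in\Sigma(s)}\frac1{1-|z|},
\end{equation}
where $\mu_0(N,p)>0$ is fixed in Lemma \ref{lions}. For large $s$, the set $\Sigma(s)$ is compact and nonempty. Under \eqref{res}, $\Sigma(s_n)$ stays at bounded hyperbolic Hausdorff distance from $\{-d_{1,n},\dots,-d_{k,n}\}$.

Second, let $Q$ be a soliton or $0$. An \emph{extension} of $Q$ is a distributional solution $U$ of the wave equation in \eqref{waveq}, locally in $L^\infty_t(H^1\times L^2)$, on a set $\{t<S(x)\}$ with $S$ $1$-Lipschitz and $S(0)=0$, such that
\[
U(x,t)=(-t)^{-a}Q\big(x/(-t)\big)\quad\mbox{for }t<-|x| .
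\]
It is \emph{self-similar} if $S$ and $U$ are positively homogeneous, of degrees $1$ and $-a$. We denote by $T_Q$ the supremum of $S$ over all self-similar extensions. By Lemma \ref{uniq}, these extensions agree with one another, so $T_Q$ is the blow-up time of the largest one. For instance, $T_Q(x)=d\cdot x$ if $Q=\omega\kappa(d)$, and $T_Q(x)=|x|$ if $Q=0$. Here is our second main result.

\begin{theorr}\label{T3}{\bf (The solitons determine the blow-up surface)} Let $x_0\in\R^N$.\\
(i) {\bf (Distance to the light cone)} There is $C>0$ such that for all small $h\ne0$, with $s=-\log|h|$,
\[
\frac1C\min_{z\in\Sigma(s)}\big(|h|-z\cdot h\big)\le T(x_0+h)-T(x_0)+|h|\le C\min_{z\in\Sigma(s)}\big(|h|-z\cdot h\big).
\]
(ii) {\bf (Tangent cones)} Let $s_n$ be as in the conclusion of Theorem \ref{T2}. At most one index satisfies $|d_i|<1$. Put $Q=\cT_{d_i}Q_i$ for this index, and $Q=0$ if there is none. Then, locally uniformly in $x\in\R^N$,
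\[
e^{s_n}\big(T(x_0+e^{-s_n}x)-T(x_0)\big)\to\min\Big(T_Q(x),\ \min_{|d_i|=1}d_i\cdot x\Big).
\]
\end{theorr}

\rem If all the speeds tend to $1$, the limit is $\min_id_i\cdot x$. This is a pyramid with light-like faces (possibly a wedge or a plane), whatever the profiles $Q_i$ are. Item (i) is the higher-dimensional form of the corner estimate of \cite{MZ12b}.

\medskip
As a consequence, characteristic points can be recognized from inside the cone.

\begin{theorr}\label{T4}{\bf (Exact blow-up rate and characteristic points)} Let $x_0\in\R^N$.\\
(i) We have $\log\gamma(s)=o(\sqrt s)$ as $s\to\infty$, and for some $C>0$ and all large $s$,
\[
\frac1C\,\gamma(s)^{\alpha+1}\le\|(w_{x_0}(s),\ps w_{x_0}(s))\|^2_{H^1\times L^2(B)}\le C\gamma(s)^{\alpha+1}.
\]
(ii) The following are equivalent:
\begin{itemize}
\item[(a)] $x_0$ is non-characteristic;
\item[(b)] $\gamma(s)$ is bounded as $s\to\infty$;
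\item[(c)] $(w_{x_0},\ps w_{x_0})$ is bounded in $H^1\times L^2(B)$, that is, $u$ blows up at the ODE rate;
\item[(d)] every sequence $s_n\to\infty$ has a subsequence along which $(w_{x_0},\ps w_{x_0})$ converges in $\cH$.
\end{itemize}
\end{theorr}

\rem That (a) implies (c) was proved in \cite{MZ05}. By (i), the rate at a characteristic point exceeds the ODE rate by less than any power of $T(x_0)-t$.

\medskip
Finally, we decide between the two cases for two classes of solutions.

\begin{theorr}\label{T5}{\bf (Odd solutions and nonnegative solutions)}\\
(i) If $u$ is odd with respect to a hyperplane, every point $x_0$ of this hyperplane is characteristic, and $|d_i|=1$ for all $i$ in Theorem \ref{T2}.\\
(ii) Let $m=1$, and assume $p\le1+2\sqrt2$ if $N=2$. If $u$ is bounded from below in the backward light cone of $(x_0,T(x_0))$ near its vertex, then $x_0$ is non-characteristic, and $(w_{x_0}(s),\ps w_{x_0}(s))\to(\kappa(d),0)$ in $\cH$ as $s\to\infty$, for some $d\in B$.
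\end{theorr}

\rem Theorem 1 of \cite{MZ15} states that $T$ is $C^1$ near any non-characteristic point with profile $\kappa(d)$. Thus, in the range of (ii), every nonnegative blow-up solution has a $C^1$ space-like blow-up surface.

\rem Item (i) produces true pyramids in every dimension. Let $G$ be an irreducible finite reflection group. Take data equal to those of the ODE solution on a large ball inside a chamber, and such that $u(gx,t)=(\det g)u(x,t)$. Every tangent cone at $0$ is then a $G$-invariant function $\min_id_i\cdot x$ with $|d_i|=1$. It is negative for $x\ne0$, by irreducibility.

\rem The pyramid found at the origin in \cite{MZ18} agrees with Theorem \ref{T3}. However, that solution is odd across the bisectrices, so their points are characteristic by (i), whereas they are described there as non-characteristic outside the origin. The obstruction is Lemma \ref{odd}: no soliton is odd across a hyperplane. We use no result of \cite{MZ18}.

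\medskip
Let us describe the method. The substitution $y=\tanh\xi$, used for stationary solutions in \cite{MZ07,Az}, has an analogue in all dimensions. It turns \eqref{eqw} into a damped Klein--Gordon equation on hyperbolic space (such coordinates are classical, see for instance Tataru \cite{Ta}). Once Proposition \ref{P1} is known, Theorem \ref{T2} follows by concentration-compactness, in the spirit of Feireisl's work \cite{Fe} in Euclidean space. The main new argument is a comparison between different vertices, which needs no linearization. A soliton seen from one vertex would carry too much mass for any vertex lying well above its blow-up plane. This bounds $T$ from above. Conversely, a soliton of a neighboring point can be followed back in time until the two vertices cannot be told apart, and then forward as a soliton of $x_0$. This bounds $T$ from below.

\medskip
The plan is the following.\\
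Section \ref{S2} introduces the hyperbolic formulation and studies the stationary solutions.\\
Section \ref{S3} contains the proof of Proposition \ref{P1}.\\
Section \ref{S4} proves Theorem \ref{T2} and controls the motion of the solitons.\\
Section \ref{S5} proves Theorems \ref{T3} and \ref{T4}, and Section \ref{S6} proves Theorem \ref{T5}.\\
The appendix gives the uniqueness of extensions.

\section{The stationary solutions on hyperbolic space}\label{S2}
\subsection{The change of variables}
With the distance \eqref{dist}, $B$ is the Klein model of the hyperbolic space $\HH$. Put
\[
\eta=1-|y|^2,\qquad r=\dist(0,y)=\operatorname{artanh}|y|,\qquad\beta=-\tfrac12\log\eta=\log\cosh r .
\]
The inverse metric is $\eta(\delta^{ij}-y^iy^j)$ and the volume element is $dV=\eta^{-(N+1)/2}dy$. From now on, $\nabla$ and $\Delta$ are hyperbolic, except when they act on $u$, $w$ or $q$. Integrals with no measure shown, and the norms $\|\cdot\|_b$ in $L^b$, refer to $dV$ on $\HH$. We have $|\nabla\beta|^2=1-\eta$ and $\Delta\beta=N-1+\eta$. The spectrum of $-\Delta$ starts at $(N-1)^2/4$, so
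\[
\|f\|^2=\int|\nabla f|^2-\lambda|f|^2,\qquad\lambda=a(N-1-a)=\frac{(N-1)^2}4-\alpha^2,
\]
defines an equivalent norm on $H^1(\HH)$.

If $f=\eta^{a/2}q$, then $|f|^{p+1}dV=|q|^{p+1}\rho\,dy$ and $|f|^2dV=|q|^2\eta^{-1}\rho\,dy$. By the Hardy inequality $\int_B|q|^2\eta^{-1}\rho\,dy\le C\|q\|_{\cH_0}^2$ of \cite{MZ03}, the map $q\mapsto f$ is an isomorphism from $\cH_0$ onto $H^1(\HH)$. Since $(-\Delta-\lambda)\eta^{a/2}=a(a+1)\eta^{a/2+1}$, integration by parts and density give $\|f\|=\|q\|_{\cH_0}$. The transform $\cT_d$ becomes $f\mapsto f\circ\ell_d$.

For a vertex $P=(x_0,t_0)$, let
\[
v_P=\eta^{a/2}w_P,\qquad \sigma_P(x,t)=(t_0-t)^2-|x-x_0|^2=\tau^2\eta .
\]
In the variables $(y,l)$, with $l=\sqrt{\sigma_P}$, the wave operator is $\partial_l^2+Nl^{-1}\partial_l-l^{-2}\Delta$. As $u=l^{-a}v_P$ and $-\log l=s+\beta$, the function $v=v_P$ solves
\begin{equation}\label{eqv}
\eta\,\ps^2v+2\alpha\ps v+2\nabla\beta\cdot\nabla\ps v+(\Delta\beta)\ps v=\Delta v+\lambda v+|v|^{p-1}v .
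\end{equation}
To compare different vertices, we will use the measure
\begin{equation}\label{nu}
d\nu_{P,s}=|v_P(s)|^{p+1}dV=\tau\,\sigma_P(x,t)^\alpha|u(x,t)|^{p+1}dx .
\end{equation}

We record some elementary facts. For $|\theta|=1$, the functions $\log(1-|y|^2)$ and $\log(1-y\cdot\theta)$ are $2$-Lipschitz on $\HH$. Indeed, $\beta$ and the Busemann function $\beta+\log(1-y\cdot\theta)$ are $1$-Lipschitz. From this, \eqref{dist} and the identity $2(1-y\cdot z)=|y-z|^2+(1-|y|^2)+(1-|z|^2)$, we get
\begin{equation}\label{geom}
\tfrac12|y-z|^2\le1-y\cdot z\le e^{2\dist(y,z)}(1-|z|^2),\qquad 1-y\cdot\theta\le2(1-y\cdot z)+2(1-z\cdot\theta).
\end{equation}
In particular, two sequences at bounded hyperbolic distance have the same limits on $\partial B$.

\subsection{Solitons and sums of solitons}
Solitons correspond to the nonzero critical points in $H^1(\HH)$ of
\[
J(f)=\frac12\|f\|^2-\frac1{p+1}\int|f|^{p+1},\qquad J'(f)=-\Delta f-\lambda f-|f|^{p-1}f .
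\]
We call these critical points solitons as well. By elliptic regularity on unit balls, they are $C^2$ and tend to $0$ at infinity. By the Sobolev inequality, they satisfy $\|f\|\ge c>0$.

\begin{lem}\label{lions}{\bf (Concentration on unit balls)} For $f\in H^1(\HH)$ and any measurable $A\subset\HH$,
\[
\int_A|f|^{p+1}\le C\|f\|^2\sup_{z\in A}\Big(\int_{\BB(z,1)}|f|^{p+1}\Big)^{\frac{p-1}{p+1}}.
\]
Hence there is $\mu_0(N,p)>0$ such that every soliton satisfies $\int_{\BB(z,1)}|f|^{p+1}\ge2\mu_0$ for some $z$.
\end{lem}
\begin{proof}
The unit balls centered on a maximal $1$-separated subset of $A$ cover $A$ with bounded overlap. Apply the Sobolev inequality on each of them and sum. For a soliton, use $\|f\|^2=\int|f|^{p+1}$.
\end{proof}

The next lemma is Lions' concentration-compactness principle \cite{Li}. Its scalar version on $\HH$ is in \cite{BS}.

\begin{lem}\label{PS}{\bf (Almost stationary sequences)} Let $f_n$ be bounded in $H^1(\HH)$, with $J'(f_n)\to0$ in $H^{-1}$. Along a subsequence, $\|f_n-\sum_{i=1}^kf^i\circ\ell_{d_{i,n}}\|\to0$, where $k\ge0$, the $f^i$ are solitons, and $\dist(d_{i,n},d_{j,n})\to\infty$ for $i\ne j$.
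\end{lem}
\begin{proof}
Consider a subsequence and $k$ sequences $d_{i,n}$ with diverging mutual distances, such that $f_n\circ\ell_{d_{i,n}}^{-1}\rightharpoonup f^i\ne0$. Each $f^i$ is a soliton, and asymptotic orthogonality gives $kc^2\le\sum\|f^i\|^2\le\sup\|f_n\|^2$. So we may take $k$ maximal. Let $g_n=f_n-\sum f^i\circ\ell_{d_{i,n}}$.

If $\int_{\BB(z_n,1)}|g_n|^{p+1}$ were bounded from below along a subsequence, Rellich's theorem would force $z_n$ to move away from all the centers $-d_{i,n}$, and would provide one more profile. Thus $\|g_n\|_{p+1}\to0$, by Lemma \ref{lions}. Testing the equations of $f_n$ and $f^i\circ\ell_{d_{i,n}}$ with $g_n$, we obtain $\|g_n\|^2\le C\|g_n\|_{p+1}+o(1)\to0$.
\end{proof}

We end with a hyperbolic version of an identity of Esteban and Lions \cite{EL}.

\begin{lem}\label{odd}{\bf (No odd soliton)} No soliton vanishes on the hyperplane $\{y_1=0\}$.
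\end{lem}
\begin{proof}
Let $f$ be such a soliton. The Killing field $X=\partial_{y_1}-y_1\sum y_j\partial_{y_j}$ generates the isometries $\ell_{be_1}$, $|b|<1$. For small $b$, put $g=f\circ\ell_{be_1}-f$. Since $f$ tends to $0$ at infinity, we have for some fixed large $R$
\[
\|g\|^2\le p\int\big(|f|+|f\circ\ell_{be_1}|\big)^{p-1}|g|^2\le\frac12\|g\|^2+C\int_{\BB(0,R)}|g|^2\le\frac12\|g\|^2+Cb^2 .
\]
By Fatou's lemma, $Xf\in L^2$. Let $e=\frac12(|\nabla f|^2-\lambda|f|^2)-\frac1{p+1}|f|^{p+1}$. The field $Z=Xf\cdot\nabla f-eX$ is divergence free, because $X$ is Killing and $J'(f)=0$. Since $Xr=y_1/|y|$ is bounded, $Z\cdot\nabla r$ is integrable on $\HH$. So the flux of $Z$ through the half-spheres $\{r=R_n,\ y_1>0\}$ tends to $0$ for some $R_n\to\infty$.

On $\{y_1=0\}$, $X$ is normal and $f=0$, so the normal component of $Z$ is $\frac12|X||\nabla f|^2$. Therefore $f$ and $\nabla f$ vanish on this hyperplane. Each component of $f1_{\{y_1>0\}}$ then solves $\Delta\varphi+(\lambda+|f|^{p-1})\varphi=0$ in $\HH$ and vanishes on an open set. By unique continuation \cite{Ar}, it is zero. The same holds on the other side, which is a contradiction.
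\end{proof}

\section{Energy estimates at an arbitrary vertex}\label{S3}
Here we prove Proposition \ref{P1}. For $v=v_P$ and a bounded Lipschitz function $\chi$ on $\HH$, we set
\begin{gather*}
Y_P(s)=\|v\|^2+\int\eta|\ps v|^2=\|(w_P,\ps w_P)\|_\cH^2,\qquad I(s)=\int\eta\,v\cdot\ps v+\alpha|v|^2,\\
E_\chi(s)=\int\chi\Big(\frac{\eta|\ps v|^2+|\nabla v|^2-\lambda|v|^2}2-\frac{|v|^{p+1}}{p+1}\Big).
\end{gather*}
We write $E(s)$ when $\chi=1$. It equals $E(w_P(s),\ps w_P(s))$.

\begin{lem}\label{ident}{\bf (Two identities)} If $Y=Y_P$ is locally bounded, then $\ps v\in L^2_{loc}(ds;L^2(\HH))$ and
\begin{align}
E_\chi'&=-2\alpha\int\chi|\ps v|^2+\int\big(|\ps v|^2\nabla\beta-\ps v\cdot\nabla v\big)\cdot\nabla\chi,\label{E1}\\
I'&=2\int\eta|\ps v|^2-Y+\int|v|^{p+1}+\int\ps v\cdot(2\nabla\beta\cdot\nabla v+v\Delta\beta).\label{E2}
\end{align}
\end{lem}
\begin{proof}
For compactly supported $\chi$, \eqref{E1} is obtained by multiplying \eqref{eqv} by $\chi\ps v$. This is justified by the local conservation laws of $u$. Take $\chi=\psi(r-R)$, with $\psi$ a nonincreasing cut-off function and $R$ large. Then $\nabla\beta\cdot\nabla\chi\le-\frac12|\nabla\chi|$, so the last integral in \eqref{E1} is at most $C\|v\|^2$. Letting $R\to\infty$ gives $\ps v\in L^2_{loc}L^2$. Now \eqref{E1} follows for all $\chi$ by dominated convergence. Multiplying \eqref{eqv} by $\psi(r-R)v$ gives \eqref{E2} in the same way.
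\end{proof}

The last integral in \eqref{E2} is $O(\|\ps v\|_2\sqrt Y)$, and $\int|v|^{p+1}=\frac{p+1}2Y-(p+1)E$. Hence
\begin{equation}\label{E3}
\frac{p-1}4Y-(p+1)E-C\|\ps v\|_2^2\le I'\le-\frac Y2+\int|v|^{p+1}+C\|\ps v\|_2^2 .
\end{equation}

\subsection{The upper bound}
\begin{lem}\label{upper}{\bf (Uniform bound)} Let $K$ be a compact subset of $\overline D\cap\{t>0\}$. There is $M$ such that for all $P=(x_0,t_0)\in K$, with $s_0=-\log t_0$,
\[
\sup_{s\ge s_0}Y_P(s)+\int_{s_0}^\infty\|\ps v_P\|_2^2\,ds\le M .
\]
\end{lem}
\begin{proof}
Suppose first that $P\in D$. Then $(w,\ps w)$ is continuous in $H^1\times L^2(B)$. It tends to $0$ there as $s\to\infty$, since the integrals of $|\partial_tu|^2$, $|\nabla u|^2$ and $|u|^{p+1}$ are multiplied by $\tau^{2\alpha+1}$ in the rescaling. By \eqref{E1},
\[
0\le E(s)\le E(s_0)=2\alpha\int_{s_0}^\infty\|\ps v\|_2^2\,ds\le Y(s_0)\le C,
\]
uniformly in $P$. As $|I|\le CY$, \eqref{E3} gives $I'\ge cY+c|I|-g$, where $g\ge0$ and $\int_s^{s+1}g\le C$. We integrate $I'\ge cI-g$ from $s$ to $\infty$, and $I'\ge-cI-g$ from $s_0$ to $s$. This gives $|I|\le C$, and then $\int_s^{s+1}Y\le C$.

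We remove the time average as in \cite{MZ03}. Since $E\ge0$, we have $\int|v|^{p+1}\le CY$. So the function $\int|v|^2+|v|^{(p+3)/2}$ and its derivative are both bounded by $C(Y+\|\ps v\|_2^2)$. It follows that this function is uniformly bounded. Let $b=2(p+3)/(5-p)$. The condition on $p$ in \eqref{waveq} means exactly that $2<b<2N/(N-2)$. By the H\"older and Sobolev inequalities and interpolation, for any $\epsilon>0$,
\[
\int|v|^{p+1}\le\|v\|_{(p+3)/2}^{p-1}\|v\|_b^2\le\epsilon\|v\|^2+C_\epsilon .
\]
Thus $Y=2E+\frac2{p+1}\int|v|^{p+1}\le\frac12Y+C$.

If $P\in\Gamma$, we apply this bound to the vertices $(x_0,t_0-\epsilon)$ and use Fatou's lemma to bound $Y_P$. Then $E$ is bounded, and \eqref{E1} bounds the dissipation.
\end{proof}

\subsection{The lower bound}
\begin{proof}[Proof of Proposition \ref{P1}]
Call $x_0$ \emph{strict} if $T(x)>T(x_0)-|x-x_0|$ for all $x\ne x_0$. The closed backward light cone of $(x_0,T(x_0))$, without its vertex, then lies in $D$. We prove the lower bound at strict points, and afterwards we show that all points are strict. The decay and covering arguments of the first two steps come from \cite{MZ16}.

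\medskip
{\bf Step 1: Small solutions decay.} Fix $\epsilon_0$ such that $Y\le4\epsilon_0$ implies $\int|v|^{p+1}\le Y/4$, and hence $Y/4\le E\le Y/2$. Let $P\in D$ with $Y_P(s_1)\le\epsilon_0$. Since $Y_P$ is continuous and $E$ is nonincreasing, $Y_P\le2\epsilon_0$ on $[s_1,\infty)$. The second inequality in \eqref{E3} gives $\int_{s_1}^\infty Y_P\le C$. Using again the monotonicity of $E$, we get
\begin{equation}\label{decay}
Y_P(s)\le C/(s-s_1).
\end{equation}

{\bf Step 2: Strict points.} Let $x_0$ be strict and $P_0=(x_0,T(x_0))$. Suppose that $Y_{P_0}<\epsilon_0$ at some physical time $t_1$. The closed section of the cone at $t_1$ lies in $D$. By continuity, $Y_P<\epsilon_0$ at time $t_1$ for all $P\in D$ in a neighborhood $\mathcal V$ of $P_0$.

Take $\epsilon$ small, and let $x'$ minimize $T(x)+\delta_0|x-x_0|$ on $|x-x_0|\le\epsilon$. As $x_0$ is strict, $x'$ is an interior point when $\delta_0<1$ is close enough to $1$. Then \eqref{nonchar} holds at $x'$, and $(x',T(x'))$ is interior to $\mathcal V$.

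Fix $A\in(1,1/\delta_0)$ and put $c=(1-\delta_0A)/2$. For small $\tau$, $t=T(x')-\tau$ and $|x-x'|\le A\tau$, the vertex $(x,t+c\tau)$ belongs to $D\cap\mathcal V$, so \eqref{decay} applies to it. A bounded number of the balls $B(x,c\tau/2)$ cover $B(x',A\tau)$. Hence $(w_{x'},\ps w_{x'})\to0$ in $H^1\times L^2(|y|<A)$. By the small data theory, $u$ is defined near $(x',T(x'))$, which is absurd.

\medskip
{\bf Step 3: All points are strict.} Suppose that $x_1$ is not strict. Among the points $x_0$ with $T(x_1)-T(x_0)=|x_1-x_0|$, choose one which is farthest from $x_1$. Then $x_0\ne x_1$, and $x_0$ is strict by the triangle inequality. Let $P_j=(x_j,T(x_j))$. Since $P_1-P_0$ is a future light-like vector, $\sigma_{P_0}\le\sigma_{P_1}$ in the backward cone of $P_0$. By \eqref{nu} and Lemma \ref{upper} at $P_1$,
\[
\int|v_{P_0}(s)|^{p+1}\le\frac{Ce^{-s}}{T(x_1)-T(x_0)} .
\]
The second inequality in \eqref{E3} now gives $\int^\infty Y_{P_0}\,ds<\infty$, in contradiction with Step 2. This proves (ii). Item (i) follows from Step 2 and Lemma \ref{upper}.
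\end{proof}

\section{Convergence to a sum of solitons}\label{S4}
From now on we fix $x_0$ and $P_0=(x_0,T(x_0))$. We let $K$ be the set of points of $\overline D$ at distance at most $T(x_0)/2$ from $P_0$. Constants may depend on $u$ and $K$. For $P\in K$, we put
\[
\Sigma_P(s)=\{z\mid\nu_{P,s}(\BB(z,1))\ge\mu_0\},\qquad\mathcal D_P(s_1,s_2)=2\alpha\int_{s_1}^{s_2}\|\ps v_P\|_2^2\,ds,
\]
so that $\Sigma=\Sigma_{P_0}$. As $\nu_{P,s}$ has bounded mass, $\Sigma_P(s)$ is compact and is covered by a bounded number of balls of radius $2$.

\subsection{The decomposition}
We need a version of Theorem \ref{T2} in which the vertex may move.

\begin{prop}\label{unif}{\bf (Decomposition when the dissipation is small)}
Let $P_n\in K\cap\Gamma$ and $s_n$ satisfy $\mathcal D_{P_n}(s_n-1,s_n+1)\to0$. Then $J'(v_{P_n}(s_n))\to0$ in $H^{-1}$. Along a subsequence, \eqref{res} holds for $w_{P_n}$ with $k\ge1$, and $\Sigma_{P_n}(s_n)$ is at bounded Hausdorff distance from $\{-d_{1,n},\dots,-d_{k,n}\}$.
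\end{prop}
\begin{proof}
Put $v_n(s)=v_{P_n}(s_n+s)$ for $|s|\le1$, and define $Y_n$ and $I_n$ accordingly. Uniformly in $s$, $v_n(s)-v_n(0)\to0$ in $L^2$, and so in $L^{p+1}$ by interpolation. Take $\psi\in C_c^\infty(-1,1)$ with $\int\psi\,ds=1$, and set $f_n=\int\psi(s)v_n(s)\,ds$.

We integrate \eqref{eqv} against $\psi$. After one integration by parts in the first term, the left-hand side tends to $0$ in $H^{-1}$. Also, $|v_n|^{p-1}v_n-|f_n|^{p-1}f_n\to0$ in $L^{(p+1)/p}\subset H^{-1}$. Therefore $J'(f_n)\to0$. Testing with $f_n$ and $v_n(0)$, we get
\begin{equation}\label{test}
\|f_n\|^2=\int|f_n|^{p+1}+o(1),\qquad\langle f_n,v_n(0)\rangle=\int|f_n|^{p+1}+o(1),
\end{equation}
where $\langle\cdot,\cdot\rangle$ is the scalar product of $\|\cdot\|$.

Next we integrate \eqref{E2} against $\psi$. We have $I_n-\alpha\|v_n(0)\|_2^2\to0$ in $L^1(-1,1)$, so $\int\psi'I_n\,ds\to0$. It follows that $\int\psi Y_n\,ds=\int|f_n|^{p+1}+o(1)$. The oscillations of the energy and of $\int|v_n|^{p+1}$ on $[-1,1]$ tend to $0$, hence so does that of $Y_n$. Thus $Y_n(0)=\int|f_n|^{p+1}+o(1)$. With \eqref{test}, this yields
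\[
\|v_n(0)-f_n\|^2+\int\eta|\ps v_n(0)|^2\to0 .
\]
Now apply Lemma \ref{PS} to $f_n$. Proposition \ref{P1} excludes $k=0$. By Lemma \ref{lions}, each center is at bounded distance from $\Sigma_{P_n}(s_n)$. Conversely, the mass of $\nu_{P_n,s_n}$ outside large balls around the centers is less than $\mu_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By Lemma \ref{upper}, $\mathcal D_{P_0}(s,\infty)\to0$. So Proposition \ref{unif} applies to any sequence $s_n\to\infty$, and a further extraction makes the $d_{i,n}$ converge. The formula for the limit of $E$ follows from \eqref{res}, since $J$ is invariant under isometries and the centers separate.
\end{proof}

\subsection{Motion of the solitons}
For $P\in K\cap\Gamma$, we say that $s$ is a \emph{$\delta$-quiet time} if $\mathcal D_P(s-1,s+1)\le\delta$.

\begin{lem}\label{quiet}{\bf (Quiet times)} For every $\epsilon>0$, there are $\delta>0$ and $C_\epsilon$ such that, at any $\delta$-quiet time $s$ of any $P\in K\cap\Gamma$:\\
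(i) $\Sigma_P(s)\ne\emptyset$, and $\nu_{P,s}(\BB(z,2))\ge\epsilon$ implies $\dist(z,\Sigma_P(s))\le C_\epsilon$.\\
(ii) If $0\le\chi\le1$ and $|\nabla\chi|\le1/R\le1$, then, with $c_p=\frac12-\frac1{p+1}$,
\[
\Big|E_\chi(s)-c_p\int\chi\,d\nu_{P,s}\Big|\le\epsilon+\frac CR .
\]
\end{lem}
\begin{proof}
A sequence of counterexamples to (i), with $\delta\to0$ and $C_\epsilon\to\infty$, would contradict Proposition \ref{unif}. For the same reason, $\int\eta|\ps v|^2$ and $\|J'(v)\|_{H^{-1}}$ are uniformly small when $\delta$ is small. This gives (ii), because
\[
2E_\chi-2c_p\int\chi|v|^{p+1}=\int\chi\eta|\ps v|^2+J'(v)[\chi v]-\int v\cdot(\nabla\chi\cdot\nabla v).\qedhere
\]
\end{proof}

\begin{prop}\label{motion}{\bf (Solitons are not created, and they move slowly)}
There are $\delta>0$ and $C$ with the following property. Let $s_1<s_2$ be $\delta$-quiet times of $P\in K\cap\Gamma$, and put $\mathcal D=\mathcal D_P(s_1,s_2)$.\\
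(i) Every point of $\Sigma_P(s_2)$ is within distance $C\big(1+\sqrt{\mathcal D\,(s_2-s_1)}\big)$ of $\Sigma_P(s_1)$.\\
(ii) If $\mathcal D\le\delta$, every point of $\Sigma_P(s_1)$ is within the same distance of $\Sigma_P(s_2)$.
\end{prop}
\begin{proof}
Let $z\in\Sigma_P(s_2)$ and $\chi=\big(1-\dist(\cdot,\BB(z,1))/R\big)_+$. By \eqref{E1} and Lemma \ref{upper},
\[
-\mathcal D-\mathcal E\le E_\chi(s_2)-E_\chi(s_1)\le\mathcal E,\qquad\mathcal E=\frac CR\Big(1+\sqrt{\mathcal D\,(s_2-s_1)}\Big).
\]
Take $R$ to be a large multiple of $1+\sqrt{\mathcal D\,(s_2-s_1)}$, and take $\delta$ small. The right-hand inequality and Lemma \ref{quiet} (ii) give $\int\chi\,d\nu_{P,s_1}\ge\mu_0/2$. By Lemma \ref{lions}, some unit ball centered in $\BB(z,R+1)$ has $\nu_{P,s_1}$-mass at least $c$, where $c>0$ does not depend on $R$ or $\delta$. Lemma \ref{quiet} (i) then proves (i). For (ii), exchange the two times and use the left-hand inequality.
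\end{proof}

We fix this $\delta$ and speak simply of quiet times. By Lemma \ref{upper}, there is $L_0$ such that every time interval of length $L_0$ contains a quiet time of any given $P\in K\cap\Gamma$. For $P_0$ itself, $\mathcal D_{P_0}(s,\infty)\to0$. So Lemma \ref{quiet} and both parts of Proposition \ref{motion} apply at all large times, and the Hausdorff distance satisfies
\begin{equation}\label{haus}
\dist_{\rm Haus}\big(\Sigma(s_1),\Sigma(s_2)\big)\le C\Big(1+\sqrt{\mathcal D_{P_0}(s_1,\infty)\,(s_2-s_1)}\Big)\qquad\mbox{for }s_2\ge s_1\gg1 .
\end{equation}
Letting $s_2\to\infty$ and then $s_1\to\infty$, we obtain
\begin{equation}\label{slow}
\log\gamma(s)=o(\sqrt s).
\end{equation}
A weaker bound holds uniformly for $P\in\Gamma$ near $P_0$: at every large quiet time $s$ of $P$,
\begin{equation}\label{slowP}
|\log(1-|z|^2)|\le C\sqrt s\quad\mbox{for all }z\in\Sigma_P(s).
\end{equation}
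Indeed, fix an interval of length $L_0$. Since $x_0$ is strict, $w_P$ is bounded in $H^1(B)$ on this interval, uniformly for $P$ near $P_0$. There we have $\nu_{P,s}(\{\eta<\epsilon\})\le C\epsilon^\alpha$, so $\Sigma_P(s)$ stays in a fixed compact set. Starting from a quiet time in this interval, Proposition \ref{motion} (i) gives \eqref{slowP}.

\section{The blow-up surface}\label{S5}
\subsection{Comparison of two vertices}
The first lemma shows that a soliton restricts the position of all other vertices.

\begin{lem}\label{force}{\bf (A soliton forces blow-up)}
Let $P,P'\in K$ with $P'-P=(h,\vartheta|h|)$, $h\ne0$ and $\theta=h/|h|$. Let $z\in\Sigma_P(s)$, where $e^{-s}=l|h|$ and $l\ge-2\vartheta$. Then some $y\in\BB(z,1)$ satisfies
\[
2l(\vartheta+y\cdot\theta)\le1-\vartheta^2+C_1l^2(1-|y|^2).
\]
\end{lem}
\begin{proof}
Let $\tau=e^{-s}$. At this physical time, the time left until $P'$ is $\tau+\vartheta|h|\ge\tau/2$. By \eqref{nu} and Lemma \ref{upper} at $P'$,
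\[
\int_{\BB(z,1)}\Big(\frac{\sigma_{P'}}{\sigma_P}\Big)_+^\alpha d\nu_{P,s}\le C .
\]
The ball has mass at least $\mu_0$, and $\alpha>0$. So $\sigma_{P'}\le C\sigma_P$ at one of its points. It remains to note that $\sigma_P=|h|^2l^2(1-|y|^2)$ and $\sigma_{P'}=\sigma_P+|h|^2\big(2l(\vartheta+y\cdot\theta)+\vartheta^2-1\big)$.
\end{proof}

For small $h\ne0$, we now use the notation
\begin{gather*}
P_h=(x_0+h,T(x_0+h)),\quad s_h=-\log|h|,\quad\theta=\frac h{|h|},\quad\vartheta=\frac{T(x_0+h)-T(x_0)}{|h|},\\
\Xi(y)=\frac{(1+\vartheta)+(1-y\cdot\theta)}{1-|y|^2}.
\end{gather*}
We have $\frac12\le\Xi(y)\le4/(1-|y|^2)$, and $\log\Xi$ is $4$-Lipschitz on $\HH$. The next result is the key step.

\begin{prop}\label{transfer}{\bf (The solitons of a neighbor come from those of $x_0$)}
For every $L>0$, there is $C_L$ such that the following holds for small $h$. If $s'$ is a quiet time of $P_h$ with $|s'-s_h|\le L$, and if $z'\in\Sigma_{P_h}(s')$, then some $z\in\Sigma(s_h)$ satisfies
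\[
1-z\cdot z'\le C_L\sqrt{\Xi(z')}\,(1-|z'|^2).
\]
\end{prop}
\begin{proof}
We go back in time with the vertex $P_h$, change the vertex, and come forward with $P_0$.

\medskip
{\bf Step 1: Going back.} Put $\Lambda=2\log(2\Xi(z'))+\Lambda_0$, where $\Lambda_0\ge L+L_0+1$ is a large constant. Choose a quiet time $s_1\in[s_h-\Lambda-L_0,s_h-\Lambda]$ of $P_h$. By \eqref{slowP}, $\Lambda\le C\sqrt{s_h}+\Lambda_0$, so $s_1\ge s_h/2$ for small $h$. Proposition \ref{motion} (i) gives $z_1\in\Sigma_{P_h}(s_1)$ with $\dist(z_1,z')\le C\sqrt\Lambda$. Let $\tau'=e^{-s_1}$ and $\epsilon=|h|/\tau'\le e^{-\Lambda}$. For $y'\in\BB(z_1,1)$,
\begin{equation}\label{small}
\epsilon\,\Xi(y')\le e^{-\Lambda}\,\Xi(z')\,e^{C\sqrt\Lambda}\le e^{-\Lambda/2+C\sqrt\Lambda}.
\end{equation}
Here $C$ does not depend on $\Lambda_0$. So the right-hand side is as small as we wish if $\Lambda_0$ is large.

\medskip
{\bf Step 2: Changing the vertex.} Consider the point with coordinates $(y',s_1)$ for $P_h$. Its coordinates $(y,s_2)$ for $P_0$ are given by $\tau=e^{-s_2}=\tau'(1-\epsilon\vartheta)$ and $\tau y=\tau'(y'+\epsilon\theta)$. At this point,
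\begin{align*}
\sigma_{P_0}&=\tau'^2\big(1-|y'|^2-2\epsilon(\vartheta+y'\cdot\theta)-\epsilon^2(1-\vartheta^2)\big),\\
\tau\tau'(1-y\cdot y')&=\tau'^2\big(1-|y'|^2-\epsilon(\vartheta+y'\cdot\theta)\big).
\end{align*}
Both $|\vartheta+y'\cdot\theta|$ and $\frac12(1-\vartheta^2)$ are at most $\Xi(y')(1-|y'|^2)$. Therefore $\tau/\tau'$, $\sigma_{P_0}/\sigma_{P_h}$ and $\cosh\dist(y,y')$ are all equal to $1+O(\epsilon\,\Xi(y'))$. By \eqref{small} and \eqref{nu}, we get $\nu_{P_0,s_2}(\BB(z_1,2))\ge\mu_0/2$ and $|s_2-s_1|\le1$.

\medskip
{\bf Step 3: Coming forward.} Since $s_2$ is large, Lemma \ref{quiet} (i) gives $\dist(z_1,\Sigma(s_2))\le C$. By \eqref{haus}, there is $z\in\Sigma(s_h)$ with $\dist(z,z')\le C\sqrt\Lambda$. As $e^{2C\sqrt\Lambda}\le C'e^{\Lambda/4}\le C_L\sqrt{\Xi(z')}$, the result follows from \eqref{geom}.
\end{proof}

\subsection{Distance to the light cone}
\begin{proof}[Proof of Theorem \ref{T3} (i)]
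We have to compare $1+\vartheta$ with $\min_{z\in\Sigma(s_h)}(1-z\cdot\theta)$. Recall that $1-y\cdot\theta$ changes by a bounded factor when $y$ moves by a bounded distance.

\medskip
{\bf The upper bound.} Let $z\in\Sigma(s_h)$. By \eqref{haus}, $z$ is at bounded distance from $\Sigma(s_h-\log2)$. Apply Lemma \ref{force} with $P=P_0$, $P'=P_h$ and $l=2$. We obtain $y$ at bounded distance from $z$, with
\[
4(1+\vartheta)-4(1-y\cdot\theta)\le2(1+\vartheta)+8C_1(1-y\cdot\theta).
\]
Here we used $1-\vartheta^2\le2(1+\vartheta)$ and $1-|y|^2\le2(1-y\cdot\theta)$. Hence $1+\vartheta\le C(1-z\cdot\theta)$.

\medskip
{\bf The lower bound.} We may assume $\vartheta<0$. Choose a quiet time $s'$ of $P_h$ such that $l=e^{-s'}/|h|$ satisfies $e^{-L_0}\le2C_1l\le1$, and take $z'\in\Sigma_{P_h}(s')$. Apply Lemma \ref{force} with $P=P_h$ and $P'=P_0$. This replaces $(\theta,\vartheta)$ by $(-\theta,-\vartheta)$, so every $l>0$ is allowed. For some $y\in\BB(z',1)$,
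\[
2l(1-y\cdot\theta)-2l(1+\vartheta)\le2(1+\vartheta)+2C_1l^2(1-y\cdot\theta).
\]
By the choice of $l$, this gives $1-z'\cdot\theta\le C(1+\vartheta)$. Let $z\in\Sigma(s_h)$ be given by Proposition \ref{transfer}. Since $\sqrt\Xi\le2\Xi$,
\[
1-z\cdot z'\le C\big((1+\vartheta)+(1-z'\cdot\theta)\big)\le C(1+\vartheta).
\]
By \eqref{geom}, $1-z\cdot\theta\le C(1+\vartheta)$.
\end{proof}

\subsection{Tangent cones}
\begin{proof}[Proof of Theorem \ref{T3} (ii)]
Put $r_n=e^{-s_n}$ and
\begin{gather*}
T_n(x)=\frac{T(x_0+r_nx)-T(x_0)}{r_n},\qquad u_n(x,t)=r_n^au(x_0+r_nx,T(x_0)+r_nt),\\
\Pi(x)=\min_{|d_i|=1}d_i\cdot x,
\end{gather*}
with $\Pi=+\infty$ if no index has $|d_i|=1$. The functions $T_n$ are $1$-Lipschitz and vanish at $0$. So it is enough to identify the limit $T_\infty$ of any convergent subsequence. By \eqref{haus} and Proposition \ref{unif}, there is $C$ such that for every fixed $b\in\R$ and all large $n$,
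\begin{equation}\label{centers}
\dist_{\rm Haus}\big(\Sigma(s_n+b),\{-d_{1,n},\dots,-d_{k,n}\}\big)\le C .
\end{equation}
We proceed in four steps.

\medskip
{\bf Step 1: $T_\infty\le\Pi$.} Let $|d_i|=1$, $\xi\ne0$ and $l\ge2$. Apply Lemma \ref{force} with $P=P_0$, $P'=P_{r_n\xi}$ and $z$ at bounded distance from $-d_{i,n}$, which is possible by \eqref{centers}. Then $y\to-d_i$, and in the limit $2l(T_\infty(\xi)-d_i\cdot\xi)\le|\xi|$. Now let $l\to\infty$.

\medskip
{\bf Step 2: The limiting solution.} For $(x,t)$ in a bounded set, with $\tau=T_n(x)-t>0$, Lemma \ref{upper} gives for large $n$
\begin{equation}\label{typeI}
\int_{B(x,\tau/2)}\big(\tau^{-2}|u_n|^2+|\nabla u_n|^2+|\partial_tu_n|^2\big)(x',t)\,dx'\le C\tau^{N-2a-2},
\end{equation}
with $C$ independent of the bounded set. Along a subsequence, $u_n\to u_\infty$ locally in $C_tL^{p+1}_x$ on $\{t<T_\infty(x)\}$. The limit is a solution, and it satisfies \eqref{typeI}. Since $v_{P_0}(s_n+b)-v_{P_0}(s_n)\to0$ in $L^2$, it is an extension of $Q$.

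We check that this extension is tame, in the sense of the appendix. By item (i) and \eqref{centers},
\begin{equation}\label{margin}
T_\infty(x)+|x|\ge c\min_{1\le i\le k}\big(|x|+d_i\cdot x\big)\quad\mbox{for all }x .
\end{equation}
Let $t_1<T_\infty(\xi)$. By Step 1, $t_1<d_i\cdot\xi$ whenever $|d_i|=1$. So the closed cap $\{|\theta|=1,\ t_1+\xi\cdot\theta\ge0\}$ contains none of the points $-d_i$. By \eqref{margin}, $T_\infty(x)\ge-(1-c')|x|$ for all $x$ with direction in this cap. Together with \eqref{typeI}, this proves tameness.

\medskip
{\bf Step 3: If $\xi\ne0$ and $T_\infty(\xi)<\Pi(\xi)$, then $u_\infty$ is singular at $(\xi,T_\infty(\xi))$.} Let $h=r_n\xi$ and fix $j\ge1$. Choose a quiet time $s_n'\in[s_n+j,s_n+j+L_0]$ of $P_h$, and $z_n'\in\Sigma_{P_h}(s_n')$. We claim that $z_n'$ stays in a compact subset of $B$.

If not, $z_n'\to\zeta\in\partial B$ along a subsequence. Proposition \ref{transfer} gives $z_n\in\Sigma(s_h)$ with
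\[
1-z_n\cdot z_n'\le C\sqrt{1-|z_n'|^2}\to0 .
\]
So $z_n\to\zeta$. By \eqref{centers}, $\zeta=-d_i$ for some $i$ with $|d_i|=1$. Let $l$ be large, and choose a quiet time $s_n''<s_n'$ of $P_h$ with $e^{-s_n''}/|h|\in[l,le^{L_0}]$. By Proposition \ref{motion} (i), $\Sigma_{P_h}(s_n'')$ contains a point which tends to $-d_i$. Lemma \ref{force}, with $P=P_h$ and $P'=P_0$, gives in the limit
\[
2l\big(d_i\cdot\xi-T_\infty(\xi)\big)\le|\xi| .
\]
This is false for large $l$, and the claim follows.

We may therefore pass to the limit in $\nu_{P_h,s_n'}(\BB(z_n',1))\ge\mu_0$. By \eqref{nu}, there is $\tau_j\in(0,e^{-j}]$ such that
\begin{equation}\label{sing}
\int_{|x-\xi|<\tau_j}|u_\infty(x,T_\infty(\xi)-\tau_j)|^{p+1}dx\ge\mu_0\,\tau_j^{-1-2\alpha}.
\end{equation}

{\bf Step 4: Conclusion.} Let $U$ be any tame extension of $Q$, with domain $\{t<S(x)\}$. By Lemma \ref{uniq}, $U=u_\infty$ where both are defined. If $T_\infty(\xi)<\min(S(\xi),\Pi(\xi))$, then $\xi\ne0$ and $U$ is bounded in $L^\infty_tL^{p+1}_x$ near $(\xi,T_\infty(\xi))$, which contradicts \eqref{sing}. Hence
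\begin{equation}\label{compare}
T_\infty\ge\min(S,\Pi).
\end{equation}
Self-similar extensions are tame, so $T_\infty\ge\min(T_Q,\Pi)$.

Next take $U(x,t)=b^au_\infty(bx,bt)$, with $b>0$. Then $S(x)=T_\infty(bx)/b\le\Pi(x)$, and \eqref{compare} gives $T_\infty(x)\ge T_\infty(bx)/b$ for all $x$ and $b$. So $T_\infty$ is homogeneous and $U=u_\infty$. This means that $u_\infty$ is a self-similar extension, and thus $T_\infty\le T_Q$. With Step 1, we conclude that $T_\infty=\min(T_Q,\Pi)$.
\end{proof}

\subsection{The blow-up rate in the whole cone}
\begin{proof}[Proof of Theorem \ref{T4}]
(i) The first assertion is \eqref{slow}.

\medskip
{\bf The upper bound.} Let $\tau=e^{-s}$ be small. For $|\theta|=1$, put $g(\theta)=\min_{z\in\Sigma(s)}(1-z\cdot\theta)$, so that $1/\gamma(s)\le g\le2$. By Theorem \ref{T3} (i) and \eqref{haus}, there is $c\in(0,\frac14]$ such that the vertex
\[
\Big(x_0+\frac\tau2\theta,\ T(x_0)-\frac\tau2+c\,g(\theta)\tau\Big)
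\]
belongs to $K$. In the variable $y$ of $P_0$, the section of its cone at time $T(x_0)-\tau$ is the ball $|y-\theta/2|<\frac12+cg(\theta)$. On the set
\[
G_\theta=\Big\{\frac12\le|y|<1,\ \Big|\frac y{|y|}-\theta\Big|^2\le c\,g(\theta)\Big\},
\]
we have $|y-\theta/2|^2\le\frac14+\frac c2g(\theta)$. So the function $\eta$ of the new vertex is at least $\frac c2g(\theta)$ on $G_\theta$. The norm of $\cH$ controls the $H^1\times L^2$ norm with weight $\eta^{\alpha+1}$. Therefore, by Lemma \ref{upper},
\[
\int_{G_\theta}\big(|w_{x_0}|^2+|\nabla w_{x_0}|^2+|\ps w_{x_0}|^2\big)\,dy\le Cg(\theta)^{-\alpha-1}.
\]
Recall that $\Sigma(s)$ is covered by a bounded number of balls $\BB(z_i,2)$. By \eqref{geom}, the set $\{2^{-j}<g\le2^{1-j}\}$ lies in the union of the sets $\{|\theta-z_i|^2\le C2^{-j}\}$. So a bounded number of the $G_\theta$, with $\theta$ in this set, cover the corresponding part of $\{\frac12\le|y|<1\}$. We sum over $0\le j\le1+\log_2\gamma(s)$, and we use Lemma \ref{upper} at $P_0$ for $|y|<\frac12$. This gives the bound $C\gamma(s)^{\alpha+1}$.

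\medskip
{\bf The lower bound.} Suppose that it fails along a sequence $s_n$, for which we may assume \eqref{res}. By Proposition \ref{P1}, $\gamma(s_n)\to\infty$. After a further extraction, $1-|d_{i,n}|$ is comparable to $1/\gamma(s_n)$ for some fixed $i$. Now
\[
\Big|\frac y{|y|}\cdot\nabla w\Big|^2dy=\eta^{-\alpha-1}\big|\partial_rv+a|y|v\big|^2dV .
\]
Hence $\partial_rv+av\to0$ in $L^2(\BB(-d_{i,n},R))$ for every $R$. We move $-d_{i,n}$ to the origin. Along a subsequence, $\partial_r$ then converges to the unit field $X$ tangent to the geodesics issuing from some point at infinity. The $i$-th profile $f$ satisfies $Xf+af=0$ along these complete geodesics. Since $f$ is bounded, $f=0$, a contradiction.

\medskip
(ii) By Theorem \ref{T3} (i), $\min_{|h|=e^{-s}}(1+\vartheta)$ is comparable to $1/\gamma(s)$. So (a) and (b) are equivalent. By (i), so are (b) and (c). Finally, (b) holds if and only if no velocity reaches $\partial B$ in any decomposition \eqref{res}. This means that $k=1$ and $|d_1|<1$ in all of them, which is (d).
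\end{proof}

\section{Odd solutions and nonnegative solutions}\label{S6}
\begin{proof}[Proof of Theorem \ref{T5} (i)]
If $|d_i|<1$ for some $i$, then the soliton $\cT_{d_i}Q_i$ is the weak limit of $w_{x_0}(s_n)$. It is odd across a hyperplane through $0$, which contradicts Lemma \ref{odd}. So $|d_i|=1$ for all $i$. Since $k\ge1$, $x_0$ is characteristic by Theorem \ref{T4}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T5} (ii)]
Let $v=v_{P_0}$ and $\Theta=\lim E(s)$. We combine an interaction estimate in the style of Bahri and Li \cite{BL} with the modified energy of Haraux and Jendoubi \cite{HJ}.

\medskip
{\bf Step 1: The profiles.} We have $v\ge-Ce^{-as}$, so all profiles are nonnegative, hence positive. Mancini and Sandeep \cite{MS} proved that the positive solution of $J'(f)=0$ in $H^1(\HH)$ is unique up to isometries if $N\ge3$, or if $N=2$ and $\lambda\le2(p+1)/(p+3)^2$. The last condition is equivalent to $p\le1+2\sqrt2$. Thus every profile has the form $R_z=\kappa_0\cosh^{-a}\dist(\cdot,z)$.

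The kernel of $J''(R_z)$ is spanned by the derivatives of $R_z$ in $z$ (see also \cite{MZ16}). Indeed, for $z=0$ it corresponds to the kernel of $\mathcal L+2(a+1)$. The operator $\mathcal L$ has a basis of polynomial eigenfunctions in $L^2_\rho$, with eigenvalue $-n(n+2a+1)$ in degree $n$. So this kernel is spanned by $y_1,\dots,y_N$.

\medskip
{\bf Step 2: A gradient inequality.} We claim that for large $s$,
\begin{equation}\label{loj}
J(v(s))-\Theta\le C\|J'(v(s))\|_{H^{-1}}^2 .
\end{equation}
It is enough to prove this along a subsequence of any sequence $s_n\to\infty$. We omit the index $n$. By Theorem \ref{T2}, $v=R+\varepsilon$, where $R=\sum_{i=1}^kR_i$, $R_i=R_{z_i}$, $\|\varepsilon\|\to0$ and $\Theta=\sum J(R_i)$. We move the $z_i$ by $o(1)$ so as to minimize $\|\varepsilon\|$. Then $\varepsilon$ is orthogonal to the kernel of each $J''(R_i)$, and
\begin{equation}\label{eps}
\|\varepsilon\|\le C\|J'(v)-J'(R)\|_{H^{-1}} .
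\end{equation}
Otherwise, $\varphi=\varepsilon/\|\varepsilon\|$ would satisfy $J''(R)\varphi\to0$ along a subsequence. Its weak limit around each center would lie in the kernel and be orthogonal to it, so it would vanish. Then $\|\varphi\|^2=p\int R^{p-1}\varphi^2+o(1)\to0$, which is absurd.

If $k=1$, \eqref{loj} follows from \eqref{eps}. Let $k\ge2$, and fix $b\in(\frac12,\min(1,\frac p2))$. Expanding around the largest $R_i$ at each point, we find
\begin{align*}
R^{p+1}-\sum_iR_i^{p+1}&\ge(p+1)\sum_{i\ne j}R_i^pR_j-C\sum_{i\ne j}(R_iR_j)^{\frac{p+1}2},\\
0\le R^p-\sum_iR_i^p&\le C\sum_{i\ne j}(R_iR_j)^b(R_i+R_j)^{p-2b}.
\end{align*}
Let $L=\dist(z_i,z_j)$. We use Fermi coordinates along the geodesic through $z_i$ and $z_j$, with arclength $\xi$ and transverse distance $\varrho$. Then $R_i=\kappa_0(\cosh\varrho\cosh\xi)^{-a}$ and $R_j=\kappa_0(\cosh\varrho\cosh(\xi-L))^{-a}$. So the integral of any expression homogeneous of degree $p+1$ in $(R_i,R_j)$ is a fixed finite multiple of its integral on the geodesic. On the geodesic, $R_iR_j\le Ce^{-aL}$. It follows that
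\[
\int R_i^pR_j\ge ce^{-aL},\quad\int(R_iR_j)^{\frac{p+1}2}=o(e^{-aL}),\quad\big\|(R_iR_j)^b(R_i+R_j)^{p-2b}\big\|_{\frac{p+1}p}\le Ce^{-abL}.
\]
Put $\mathcal I=\sum_{i\ne j}\int R_i^pR_j=\sum_{i\ne j}\langle R_i,R_j\rangle$. We obtain $J(R)\le\Theta-\frac12\mathcal I+o(\mathcal I)$ and $\|J'(R)\|^2_{H^{-1}}=o(\mathcal I)$. Since $J(v)\le J(R)+\|J'(R)\|_{H^{-1}}\|\varepsilon\|+C\|\varepsilon\|^2$, \eqref{loj} follows from \eqref{eps}.

\medskip
{\bf Step 3: Convergence.} Let $G=(-\Delta-\lambda)^{-1}$ and $g=GJ'(v)$, so that $\|g\|=\|J'(v)\|_{H^{-1}}$. On unit balls, $|v|^{p-1}$ is uniformly bounded in $L^{b'}$ for some $b'>\max(2,N/2)$. By the $H^2$ estimate, $|v|^{p-1}G$ and its adjoint are bounded on $L^2$. Hence $\ps g=\ps v-pG(|v|^{p-1}\ps v)$ satisfies $\|\ps g\|_2\le C\|\ps v\|_2$. By \eqref{eqv},
\[
\frac d{ds}\int\eta\,g\,\ps v\le-\frac12\|g\|^2+C\|\ps v\|_2^2 .
\]
For small $\epsilon>0$, put $H=E-\Theta+\epsilon\int\eta\,g\,\ps v$. Using \eqref{E1} and \eqref{loj}, we get
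\[
H'\le-c\big(\|g\|^2+\|\ps v\|_2^2\big),\qquad H\le C\big(\|g\|^2+\|\ps v\|_2^2\big),\qquad H\to0 .
\]
So $0\le H\le Ce^{-cs}$, and $\int_s^\infty\|\ps v\|_2^2\le Ce^{-cs}$. Therefore $v(s)$ converges in $L^2(\HH)$. In \eqref{res}, this forces $k=1$ and $|d_1|<1$, with a limit $\kappa(d)$ independent of the sequence. The convergence thus holds in $\cH$, and $x_0$ is non-characteristic by Theorem \ref{T4}.
\end{proof}

\appendix
\section{Uniqueness outside the light cone}
We call an extension $U$ \emph{tame} if the following holds for every point $(\xi,t_1)$ of its domain. There is a neighborhood $\mathcal O$ in $\R^{N+1}$ of the compact set
\[
\mathcal K=\{(x,-|x|)\mid1\le|x|\le2,\ t_1|x|+\xi\cdot x\ge0\}
\]
such that the functions $\tau^aU(\tau x,\tau t)$ are defined on $\mathcal O$, and bounded in $H^1(\mathcal O)$, for large $\tau$. Rescalings of a tame extension are tame.

\begin{lem}\label{uniq}{\bf (Uniqueness of extensions)} Self-similar extensions are tame. Two tame extensions of the same $Q$ coincide on the intersection of their domains.
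\end{lem}
\begin{proof}
Let $S$ be homogeneous, $t_1<S(\xi)$, $|\theta|=1$ and $t_1+\xi\cdot\theta\ge0$. As $R\to\infty$,
\[
R\,(S(\theta)+1)\ge S(\xi)-|R\theta-\xi|+R\to S(\xi)+\xi\cdot\theta>0 .
\]
So $\mathcal K$ lies in the domain, which proves the first assertion.

Let $U_1$ and $U_2$ be tame, let $(\xi,t_1)$ belong to both domains, and let $\mathcal C$ be its open backward light cone. In $\mathcal C$, the difference $Z=U_1-U_2$ is supported in $\mathcal A=\mathcal C\cap\{t\ge-|x|\}$, and
\[
|(\partial_t^2-\Delta_x)Z|\le V|Z|,\qquad V=p(|U_1|+|U_2|)^{p-1}1_{\mathcal A}.
\]
On $\mathcal A$, we have $0\le|x|+t\le t_1+\xi\cdot x/|x|$. So the set $\mathcal A_\tau=\mathcal A\cap\{-2\tau\le t\le-\tau\}$ has measure $O(\tau^N)$, and $\tau^{-1}\mathcal A_\tau$ lies in any given neighborhood of $\mathcal K$ for large $\tau$.

Let $b=2(N+1)/(N-1)$, the Sobolev exponent of $\R^{N+1}$. Tameness and the H\"older inequality give
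\[
\|U_j\|_{L^b(\mathcal A_\tau)}\le C\tau^{-\alpha},\qquad\|V\|_{L^{(N+1)/2}(\mathcal A_\tau)}\le C\tau^{-\epsilon},\qquad\epsilon=\frac2{N+1}-\frac{p-1}b>0 .
\]
Summing over dyadic $\tau$, we see that $Z\in L^b(\mathcal C)$ and $V\in L^{(N+1)/2}(\mathcal C)$.

Let $\psi$ be smooth, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$, and put $\psi_\tau(t)=\psi(t/\tau)$. In $\mathcal C$, $\psi_\tau Z$ is the retarded solution of the linear wave equation whose source is the sum of two terms, both extended by zero outside $\mathcal C$. The first is bounded by $V|\psi_\tau Z|$. For it we use Strichartz's estimate \cite{St}: the retarded solution operator maps $L^{b/(b-1)}(\R^{N+1})$ into $L^b(\R^{N+1})$. The second is $2\psi_\tau'\partial_tZ+\psi_\tau''Z$. After rescaling by $\tau$, it is bounded in $L^2$ by tameness, so the energy and Sobolev inequalities bound its contribution by $C\tau^{-\alpha}$. Thus, for any $t_2\le t_1$ and $\mathcal C'=\mathcal C\cap\{t<t_2\}$,
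\[
\|\psi_\tau Z\|_{L^b(\mathcal C')}\le C\|V\|_{L^{(N+1)/2}(\mathcal C')}\|\psi_\tau Z\|_{L^b(\mathcal C')}+C\tau^{-\alpha}.
\]
Take $t_2$ so negative that the first term can be absorbed, and let $\tau\to\infty$. We get $Z=0$ in $\mathcal C'$. The same estimate, on finitely many successive time intervals where $V$ is small, gives $Z=0$ in $\mathcal C$.
\end{proof}

\end{document}
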